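\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}

\title[Touchdown for MEMS with nonlinear bending]
{Touchdown in a free boundary problem for MEMS with nonlinear bending:\\ occurrence, exact rate, and regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Singularity formation is studied for the quasilinear fourth-order free boundary problem describing a clamped elastic strip that is attracted electrostatically by a ground plate. A solution with bounded slope is shown either to be global and to approach the steady states, or to touch down at a finite time $T_m$. In the latter case the gap closes exactly at the rate $(T_m-t)^{1/3}$, the deflection stays bounded in $C^{1,1/3}$, and blow-up limits solve the small aspect ratio equation. For every voltage and aspect ratio, touchdown occurs for a nonempty open set of initial data. For thin devices the slope bound is automatic. Touchdown is then the only singularity, and it takes place at every voltage above the pull-in value of the small aspect ratio model.
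\end{abstract}

\keywords{MEMS, free boundary problem, bending, touchdown, quenching rate}
\subjclass[2020]{35R35, 35B44, 35K59, 35B65, 74F15}

\maketitle

\section{Introduction}\label{s1}

In its simplest form, an electrostatic microelectromechanical system (MEMS) is a capacitor with one flexible electrode. A voltage pulls this electrode, a thin clamped strip, towards a rigid ground plate, and elasticity pulls it back. When the first effect wins, the strip hits the plate. This \emph{touchdown}, or \emph{pull-in}, limits the operating range of a sensor and is the working principle of a switch \cite{BP03,Survey}.

\medskip

The strip bounds the region in which the electrostatic potential is harmonic, so that its deflection solves a free boundary problem. Lauren\c{c}ot and Walker \cite{LW2} derived this problem without linearizing the curvature. They proved local well-posedness, and global existence for small voltages and small data. They expected solutions to break down at large voltages, and observed that a breakdown could be a touchdown or the blow-up of a norm \cite[Remark~3.2]{LW2}. To our knowledge, no solution of their model has been shown to touch down. Moreover, the way in which touchdown takes place has remained open even for the scalar fourth-order equation that approximates the model, where the available description is formal and numerical \cite{LL12}.

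In this paper we show that the slope of the strip is the only obstruction to a complete alternative between relaxation and touchdown, and that this obstruction is absent in thin devices. We prove that touchdown occurs, that it is stable, and that it obeys a universal rate. No maximum principle is available for the deflection. It is replaced by a scale-invariant local bound on the dissipation of energy. Section~\ref{s2} recalls the model and earlier work, and Section~\ref{s3} states the results. The remaining sections contain the proofs.

\section{The Model}\label{s2}

\subsection{The Free Boundary Problem}

Let $I:=(-1,1)$. We denote by $\beta>0$ the bending stiffness, by $\tau\ge0$ the tension, and by $\ve>0$ the aspect ratio. The parameter $\lambda>0$ is proportional to the square of the voltage. When damping dominates inertia, the deflection $u=u(t,x)>-1$ solves
\begin{equation}\label{u}
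\partial_t u+\mathcal{K}(u)=-\lambda\big(\ve^2|\partial_x\psi|^2+|\partial_z\psi|^2\big)(t,x,u(t,x))\,,\qquad t>0\,,\ x\in I\,,
\end{equation}
where
\begin{align*}
\mathcal{K}(u):=\ &\beta\,\partial_x^2\Big(\frac{\partial_x^2u}{(1+\ve^2(\partial_xu)^2)^{5/2}}\Big)+\frac52\,\ve^2\beta\,\partial_x\Big(\frac{\partial_xu\,(\partial_x^2u)^2}{(1+\ve^2(\partial_xu)^2)^{7/2}}\Big)\\
&-\tau\,\partial_x\Big(\frac{\partial_xu}{(1+\ve^2(\partial_xu)^2)^{1/2}}\Big)\,,
\end{align*}
together with
\begin{equation}\label{bc}
u(t,\pm1)=\partial_xu(t,\pm1)=0\,,\qquad u(0)=u^0\,.
\end{equation}
The potential $\psi$ is determined by
\begin{equation}\label{psi}
\ve^2\partial_x^2\psi+\partial_z^2\psi=0\ \text{ in }\{x\in I,\ -1<z<u(t,x)\}\,,\qquad \psi=\frac{1+z}{1+u}\ \text{ on the boundary}\,.
\end{equation}

We write $\|\cdot\|_p$ for the norm of $L_p(I)$ and $H^s_D(I)$ for the functions in $H^s(I)$ with clamped ends, and we put
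$$
\cU:=\{v\in H^4_D(I)\,;\, v>-1\}\,.
$$
We use three facts from \cite[Theorem~3.1, Corollary~4.6, Proposition~4.1]{LW2}.
\begin{itemize}
\item[(F1)] For $u^0\in\cU$, problem \eqref{u}-\eqref{psi} has a unique maximal solution $u\in C([0,T_m),\cU)\cap C^1([0,T_m),L_2(I))$.
\item[(F2)] If $u$ is bounded in $H^{15/4}(I)$ and bounded away from $-1$ on $[0,T_m)$, then $T_m=\infty$.
\item[(F3)] The right-hand side of \eqref{u} is an analytic map from $\{v\in H^3_D(I)\,;\,v>-1\}$ to $L_2(I)$.
\end{itemize}
By (F3), the linearization of \eqref{u} is a lower order perturbation of a sectorial operator. Standard parabolic theory \cite[Section~8.3]{Lunardi}, \cite[Section~12]{Amann93} therefore gives $u\in C^1((0,T_m),H^4_D(I))$. It also shows that $T_m$ is lower semicontinuous in $u^0\in\cU$, and that $u$ depends continuously on $u^0$ in $C([0,T],C^1(\bar I))$ for $T<T_m$.

\subsection{Small Deformation and Membrane Models}

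If $\mathcal{K}(u)$ is replaced by $\beta\partial_x^4u-\tau\partial_x^2u$, then every finite time singularity is a touchdown \cite{LW1}, see also \cite{LW3D} for plates. These results give no information on the rate or on the regularity at touchdown. For $\beta=0$, a finite time singularity at large voltages is established in \cite{ELW3}, but its nature is not identified there.

\subsection{Small Aspect Ratio Model}

For $\ve=0$ the problem reduces to
\begin{equation}\label{sg}
\partial_tu+\beta\partial_x^4u-\tau\partial_x^2u=-\frac{\lambda}{(1+u)^2}
\end{equation}
with \eqref{bc}. Let $\lambda_*$ be the supremum of the voltages for which \eqref{sg} has a steady state in $\cU$. It is shown in \cite{LW14} that $0<\lambda_*<\infty$, that \eqref{sg} is locally well-posed, and that even solutions touch down in finite time when $\lambda>\lambda_*$. Global solutions at small voltages are studied in \cite{WZ}. Lindsay and Lega \cite{LL12} found, by asymptotics and numerics, a self-similar touchdown with height $(T_m-t)^{1/3}$ and width $(T_m-t)^{1/4}$. Rigorous rates \cite{EGG} and optimal H\"older estimates \cite{DWW,WY} are known for the second-order equation $\beta=0$.

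\section{Main Results}\label{s3}

Our first result holds for all values of the parameters.

\begin{thm}[{\bf Relaxation or Touchdown}]\label{T1}
Let $u^0\in\cU$ and assume that the solution to \eqref{u}-\eqref{psi} satisfies
\begin{equation}\label{slope}
\sup_{0\le t<T_m}\|\partial_xu(t)\|_\infty<\infty\,.
\end{equation}
Then there are $c,C>0$ such that the following hold.
\begin{itemize}
\item[(i)] For $s,t\in[0,T_m)$ and $x,y\in\bar I$,
\begin{align*}
|u(t,x)-u(s,x)|&\le C|t-s|^{1/3}\,,\\
|\partial_xu(t,x)-\partial_xu(s,y)|&\le C\big(|t-s|^{1/12}+|x-y|^{1/3}\big)\,.
\end{align*}
\item[(ii)] If $T_m=\infty$, then $1+u\ge c$. The orbit is relatively compact in $C^3(\bar I)$, and its cluster points as $t\to\infty$ are steady states.
\item[(iii)] If $T_m<\infty$, then $u(t)$ has a limit $u(T_m)$ in $C^1(\bar I)$, and the touchdown set $\Sigma:=\{x\,;\,u(T_m,x)=-1\}$ is a nonempty compact subset of $I$. On $[0,T_m]\times\bar I$,
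\begin{equation}\label{rate}
c\min\{1,(T_m-t)^{1/3}\}\le1+u(t,x)\le C\big((T_m-t)^{1/3}+\mathrm{dist}(x,\Sigma)^{4/3}\big)\,.
\end{equation}
\item[(iv)] If $T_m<\infty$ and $x_0\in\Sigma$, then every sequence $r\to0$ has a subsequence along which
$$
V_r(t,x):=r^{-4/3}\big(1+u(T_m+r^4t,x_0+rx)\big)
$$
converges locally uniformly in $(-\infty,0]\times\R$. The limit $V$ solves
$$
\partial_tV+\beta\partial_x^4V=-\lambda V^{-2}\quad\text{for }t<0\,,\qquad c|t|^{1/3}\le V\le C\big(|t|^{1/3}+|x|^{4/3}\big)\,.
$$
\end{itemize}
The constants depend only on $\beta$, $\tau$, $\lambda$, and on upper bounds for $\ve$, $\|\partial_x^2u^0\|_2$, and the supremum in \eqref{slope}.
\end{thm}

By \eqref{rate}, the minimal gap is comparable to $(T_m-t)^{1/3}$, so the parabolic H\"older exponent in (i) is optimal. The strip meets the plate tangentially, and touchdown in infinite time is impossible. Part~(iv) says that the small aspect ratio equation governs the singularity whatever the actual aspect ratio is.

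We call a solution \emph{touching} if $T_m<\infty$ and \eqref{slope} holds. Such solutions always exist.

\begin{thm}[{\bf Occurrence and Stability of Touchdown}]\label{T2}
Let $\ve>0$ and $\lambda>0$.
\begin{itemize}
\item[(i)] Given $M>0$, there are $m_0,c,C>0$ with the following property. If $u^0\in\cU$, $\|\partial_x^2u^0\|_2\le M$, and $m:=\min(1+u^0)\le m_0$, then the solution is touching and $cm^3\le T_m\le Cm^3$.
\item[(ii)] The initial data of touching solutions form an open subset of $\cU$, on which $T_m$ is continuous.
\end{itemize}
\end{thm}

For thin devices, assumption \eqref{slope} can be removed.

\begin{thm}[{\bf Thin Devices}]\label{T3}
Given $M,\bar\lambda>0$, there are $\ve_0,P_*>0$ such that
$$
\sup_{0\le t<T_m}\|\partial_xu(t)\|_\infty\le P_*
$$
whenever $\ve\le\ve_0$, $\lambda\le\bar\lambda$, and $u^0\in\cU$ satisfies $\|\partial_x^2u^0\|_2\le M$. In this range, touchdown is thus the only finite time singularity. If \eqref{u}-\eqref{psi} has no steady state, then all these solutions touch down in finite time.
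\end{thm}

The constants in Theorem~\ref{T1} are then uniform as $\ve\to0$. This identifies the pull-in voltage of thin devices and yields the touchdown rate for \eqref{sg}.

\begin{cor}[{\bf Pull-In Voltage and Small Aspect Ratio Limit}]\label{C4}\hfill
\begin{itemize}
\item[(i)] Fix $\lambda>0$ and $u^0\in\cU$. Let $u_\ve$ be the solution to \eqref{u}-\eqref{psi} and $u_0$ the solution to \eqref{sg}, \eqref{bc}, with maximal times $T_m^\ve$ and $T_m^0$. Then $u_0$ satisfies the estimates of Theorem~\ref{T1}(i)-(iii), and $T_m^\ve\to T_m^0$ as $\ve\to0$. If each solution is kept constant after its touchdown time, then $u_\ve\to u_0$ in $C([0,T],C^1(\bar I))$ for all $T>0$.
\item[(ii)] Let $\lambda>\lambda_*$ and $M>0$. If $\ve$ is small enough, then every solution with $\|\partial_x^2u^0\|_2\le M$ is touching. In particular, this holds for the strip starting from rest.
\item[(iii)] Let $0<\lambda<\lambda_*$. If $\ve$ is small enough, then \eqref{u}-\eqref{psi} has global solutions and steady states.
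\end{itemize}
\end{cor}

\begin{rem}
Outside the range of Theorem~\ref{T3} we do not exclude that the slope becomes unbounded. We do not prove that the limit $V$ in Theorem~\ref{T1}(iv) is unique or self-similar, and we do not consider inertia.
\end{rem}

The proofs rest on one observation. A profile of class $C^{1,1/3}$ has, at scale $R$, a bending energy of order $R^{-1/3}$, which \emph{decreases} with $R$. Proposition~\ref{P:diss} bounds the dissipation in a parabolic cylinder of size $R$ by this quantity. On the other hand, a saturated H\"older seminorm, or a gap of size $r^{4/3}$, forces a dissipation of order $r^{-1/3}$ at scale $r$. This is contradictory when $R\gg r$. Examining the scale at which a H\"older seminorm is attained is an idea used in \cite{DWW,WY}. Deriving a blow-up rate from energy bounds or from the absence of entire solutions goes back to \cite{GK,PQS}.

\section{The Electrostatic Potential}\label{s4}

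After rescaling time we may assume that $\beta=1$. From now on subscripts denote derivatives. We undo the anisotropic scaling by setting
$$
h:=\ve(1+u)\,,\qquad\Lambda:=\lambda\ve^3\,,\qquad\Psi(t,x,z):=\psi(t,x,z/\ve-1)\,.
$$
Then $\Psi$ is harmonic in $\Omega:=\{x\in I,\ 0<z<h(t,x)\}$ and equals $z/h$ on $\partial\Omega$. Put $g(t,x):=|\nabla\Psi(t,x,h(t,x))|^2$ and
$$
b(p):=(1+p^2)^{-5/4}\,,\quad w:=\int_0^{h_x}b(p)\,\rd p\,,\quad\Phi:=b(h_x)w_{xx}\,,\quad\sigma:=\frac{h_x}{\sqrt{1+h_x^2}}\,.
$$
The variable $w$ is classical for elastic graphs, see \cite{DG}. Since $\Phi=b^2h_{xxx}+bb'h_{xx}^2$, equation \eqref{u} becomes
\begin{equation}\label{h}
h_t+\Phi_x=\tau\sigma_x-\Lambda g\,.
\end{equation}

The transform of $\Psi$ to a fixed rectangle is an analytic $H^2$-valued function of $u$, see the proof of \cite[Proposition~5]{ELW1}. Hence, for $t>0$, $\Psi_t$ is a harmonic function in $H^1(\Omega)$. It equals $-\Psi_zh_t$ on the graph of $h$ and vanishes on the rest of $\partial\Omega$. For a $C^1$ function $\eta=\eta(t,x)$, the transport theorem and Green's formula give
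\begin{equation}\label{shape}
\frac{\rd}{\rd t}\int_\Omega\eta|\nabla\Psi|^2=-\int_I\eta gh_t+\int_\Omega\eta_t|\nabla\Psi|^2-2\int_\Omega\eta_x\Psi_x\Psi_t\,.
\end{equation}
With $\eta=1$ we recover the energy identity, which is known from \cite{LW1} for linear bending:
\begin{equation}\label{energy}
\cE'=-\|h_t\|_2^2\,,\qquad\cE:=\int_I\Big(\frac{w_x^2}{2}+\tau\big(\sqrt{1+h_x^2}-1\big)\Big)-\Lambda\int_\Omega|\nabla\Psi|^2\,.
\end{equation}
The Cauchy-Schwarz inequality on vertical segments and comparison with $z/h$ yield
\begin{equation}\label{dir}
\int_I\frac1h\le\int_\Omega|\nabla\Psi|^2\le\int_I\frac{1+h_x^2}{h}\,.
\end{equation}

In this section and the next, we fix $T\in(0,T_m)$ and numbers $L\ge1$, $P\ge1+\sqrt\tau$, $N>0$ such that
\begin{gather}
\|u_x(t)\|_\infty\le P\quad\text{for }t\in[0,T]\,,\qquad\ve P\le L\,,\label{HP}\\
[h_x(t)]\le N\quad\text{for }t\in[0,T]\,,\qquad\|h_{xx}(0)\|_2\le N\,.\label{HN}
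\end{gather}
Here $[\,\cdot\,]$ is the H\"older seminorm of exponent $1/3$ in $x$. In these two sections, \emph{all constants $c,C$ depend only on $L$}. We set $R_0:=1/(8P)$. Then $\tau R_0^2\le1$, and $h\ge\ve/2$ within distance $4R_0$ of $\pm1$.

Extending $h$ by $\ve$ outside $I$ preserves the bound on $[h_x]$. Since $h>0$ and $h(y)+h(2x-y)\le2h(x)+2N|x-y|^{4/3}$, we have
\begin{equation}\label{growth}
h(y)\le2h(x)+2N|x-y|^{4/3}\,,\qquad x,y\in\bar I\,.
\end{equation}

\begin{lem}\label{L:pot}
Let $\ell(x):=\min\{h(x),\ve,N^{-3}\}$ and $X=(x,z)\in\bar\Omega$.
\begin{itemize}
\item[(i)] If $\omega\in H^1_0(\Omega)$ solves $-\Delta\omega=S\in L_\infty(\Omega)$ and $\rho\le\ell(x)/(8L)$, then
$$
|\nabla\omega(X)|\le C\sup_{\Omega\cap B_\rho(X)}\big(\rho^{-1}|\omega|+\rho|S|\big)\,.
$$
\item[(ii)] $|\nabla\Psi(X)|\le C/\ell(x)$.
\item[(iii)] $h(x)^2g(x)\to1$, uniformly, as $N^3h(x)+h(x)/(1-|x|)\to0$.
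\end{itemize}
\end{lem}

\begin{proof}
The disc $B_\rho(X)$ cannot meet both the graph and the ground plate. After dilation by $1/\rho$, the graph has slope at most $L$, and the seminorm of its slope is at most $1$. As $h_x(\pm1)=0$, these properties persist, up to a constant, under reflection across the lateral sides. Thus (i) follows from odd reflection and the $C^{1,1/3}$ boundary estimate \cite[Corollary~8.36]{GT}.

For (ii), take $\rho=\ell(x)/(8L)$ and note that $0\le\Psi\le1$. If $B_\rho(X)$ misses the lateral sides, then $\Psi$ is constant on $\partial\Omega\cap B_\rho(X)$, and the same estimate applies. Otherwise $h\le2\ve$ there, and we apply it to the odd reflection of $\Psi-z/\ve$. This function is bounded. Its boundary values $1-h/\ve$ on the graph are bounded in $C^{1,1/3}$ after dilation, since $\rho L\le\ve$ and $N\rho^{4/3}\le\ve$.

For (iii), consider a sequence of configurations along which the indicated quantity tends to zero. The positive functions $y\mapsto h(x+h(x)y)/h(x)$ equal $1$ at $0$, and the seminorms of their derivatives tend to zero. They therefore converge to $1$ in $C^1_{\rm loc}(\R)$, while the lateral sides recede to infinity. By the boundary estimate, the dilated potentials converge with their gradients, up to the boundary, to a bounded harmonic function in $\R\times(0,1)$ with boundary values $0$ and $1$. This function is $z$.
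\end{proof}

If $h(x)\le\ve/2$, then $1-|x|\ge\ve/(2L)$. Hence there is $c_0\in(0,1/4]$, depending only on $L$, such that with
$$
d_*:=c_0\min\{\ve,N^{-3}\}
$$
we have
\begin{equation}\label{g}
|\nabla\Psi|\le\frac{C}{\min\{h,d_*\}}\ \text{ in }\bar\Omega\,,\qquad g\ge\frac1{2h^2}\ \text{ where }h\le2d_*\,.
\end{equation}

The next lemma localizes the gradient structure of the electrostatic force. We only use this structure where the gap is thinner than a threshold $d$.

\begin{lem}\label{L:loc}
Let $x_0\in\bar I$, $R>0$, and $0<d\le\min\{R,d_*\}$. Fix a smooth function $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[0,1]$, and $\chi=0$ on $[2,\infty)$. Set
\begin{equation}\label{zeta}
\zeta(x):=\Big(1+\frac{(x-x_0)^2}{R^2}\Big)^{-3/4},\qquad\eta:=\zeta\,\chi(h/d)\,,\qquad\cC:=\int_\Omega\eta|\nabla\Psi|^2\,.
\end{equation}
Then, on $(0,T]$,
$$
0\le\cC\le Cd\int_I\zeta g\,,\qquad\Big|\cC'+\int_I\zeta gh_t\Big|\le C\int_I\zeta|h_t|\Big(\frac1{d^2}+\frac{\sqrt g}{d}\Big)\,.
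$$
\end{lem}

\begin{proof}
On $\Theta:=\{x\,;\,h(x)\le2d\}$, \eqref{g} gives $\int_0^h|\nabla\Psi|^2\,\rd z\le C/h\le Cdg$. This proves the first claim. It also gives
$$
(\zeta-\eta)g\le C\zeta d^{-2}\,,\qquad\int_0^h|\eta_t||\nabla\Psi|^2\,\rd z\le C\zeta|h_t|d^{-2}\,,
$$
because both expressions vanish where $h<d$. In view of \eqref{shape}, it remains to estimate $\int_\Omega S\Psi_t$ for $S:=\eta_x\Psi_x$. Note that
\begin{equation}\label{S}
|S(y,z')|\le\frac{C\zeta(y)}{d\,h(y)}\,\mathbf{1}_\Theta(y)\,.
\end{equation}
Let $\omega\in H^1_0(\Omega)$ solve $-\Delta\omega=S$. Since $\Psi_t$ is harmonic, $\int_\Omega S\Psi_t=-\int_{\partial\Omega}\Psi_t\,\partial_n\omega$. Moreover, $|\Psi_t|\le\sqrt g\,|h_t|$ on the graph and $\Psi_t=0$ elsewhere on $\partial\Omega$. It thus suffices to prove that $|\nabla\omega(X)|\le C\zeta(x)/d$ at each point $X=(x,h(x))$.

Put $m:=\min\{h(x),d\}$ and $\rho:=m/(8L)$. By Lemma~\ref{L:pot}(i) and \eqref{S}, we only need
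\begin{equation}\label{om}
|\omega(X')|\le\frac{Cm}{d}\,\zeta(x')\qquad\text{for }X'=(x',z)\in\Omega\cap B_\rho(X)\,.
\end{equation}
Let $\Gamma$ be the Green function of $\Omega$. We claim that $\Gamma(X',Y)\le k(x'-y)$ for all $Y=(y,z')\in\Omega$ with $y\in\Theta$, where $k\ge0$ satisfies
\begin{equation}\label{k}
\int_\R k\le Cm\,,\qquad k(\xi)\le Cm\,d^{1/2}|\xi|^{-3/2}\quad\text{for }|\xi|\ge d/2\,.
\end{equation}
Comparison with the upper half plane gives, for all $X',Y\in\Omega$,
\begin{equation}\label{half}
\Gamma(X',Y)\le\frac1{4\pi}\log\Big(1+\frac{4h(x')h(y)}{(x'-y)^2}\Big)\,.
\end{equation}

If $h(x)\le8d$, then $h(x')\le Cm$. By \eqref{growth} and $h(y)\le2d$ we may take
$$
k(\xi):=\log\Big(1+\frac{Cm^2}{\xi^2}\Big)+Cm\min\big\{N|\xi|^{-2/3},d\,\xi^{-2}\big\}\,.
$$
Its integral is at most $Cm(1+N^{3/4}d^{1/4})\le Cm$, and $k(\xi)\le Cmd\,\xi^{-2}$. So \eqref{k} holds.

If $h(x)>8d$, then $m=d$ and $|x-y|\ge3h(x)/(4L)$. In the intersection of $\Omega$ with the disc of center $X$ and radius $h(x)/(4L)$, the function $\Gamma(\cdot,Y)$ is harmonic. By \eqref{half} it is at most $Ch(x)d\,|x-y|^{-2}$ there, and it vanishes on $\partial\Omega$. The vertical half line above $X$ lies outside $\Omega$. Comparison with the harmonic measure of the circle in the slit disc therefore gives
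$$
\Gamma(X',Y)\le C\Big(\frac d{h(x)}\Big)^{1/2}\frac{h(x)d}{|x-y|^2}\le C\Big(\frac d{|x-y|}\Big)^{3/2}\,.
$$
As $|x-y|\ge cd$, we may take $k(\xi):=C\min\{1,(d/|\xi|)^{3/2}\}$. The claim is proved.

Now \eqref{S} yields $|\omega(X')|\le Cd^{-1}\int_\R\zeta(y)k(x'-y)\,\rd y$. Where $2|x'-y|\le R+|x'-x_0|$ we have $\zeta(y)\le C\zeta(x')$, so this part of the integral is at most $Cm\zeta(x')$. By \eqref{k} and $\int_\R\zeta\le CR$, the remaining part is at most
$$
Cm\,d^{1/2}R\,(R+|x'-x_0|)^{-3/2}\le Cm\,\zeta(x')\,.
$$
This proves \eqref{om}.
\end{proof}

\section{Dissipation and H\"older Estimates}\label{s5}

We begin with an estimate at a fixed time, which exploits the sign of $g$. For a closed interval $J\subset\bar I$ of length $\rho$, let $J^*$ be the set of points of $\bar I$ within distance $\rho$ of $J$, and put
$$
X_J:=\|h_t\|_{L_1(J^*)}+N\rho^{-5/3}\,.
$$

\begin{lem}\label{L:cell}
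If $\rho\le R_0$ and $\Lambda\rho^{8/3}\le Nd_*^2$, then
\begin{gather*}
\Lambda\int_Jg+\|w_{xx}\|_{L_\infty(J)}+\rho^{-1}\|w_x\|_{L_\infty(J)}\le CX_J\,,\\
\|w_x\|_{L_\infty(J)}^2\le C\min\{1,N\rho^{1/3}\}\,X_J\,.
\end{gather*}
\end{lem}

\begin{proof}
The oscillations of $w$ and $\sigma$ on $J^*$ are at most $o:=C\min\{1,N\rho^{1/3}\}$. By the mean value theorem for second differences, each subinterval of $J^*$ of length $\rho$ contains a point at which $|\Phi|\le Co\rho^{-2}\le CX_J$. Integrating \eqref{h} gives
\begin{equation}\label{int}
\Phi(y')-\Phi(y)+\Lambda\int_y^{y'}g=\tau\big(\sigma(y')-\sigma(y)\big)-\int_y^{y'}h_t\,.
\end{equation}
For $y,y'\in J^*$, the modulus of the right-hand side is at most $CX_J$, as $\tau\rho^2\le1$.

If $J^*$ has length $3\rho$, we choose such points $y,y'$ in its two outer thirds. Since $g\ge0$, we obtain $\Lambda\int_Jg\le CX_J$. Otherwise $J$ lies within distance $2R_0$ of $\pm1$, so that $h\ge d_*$ on $J$. Then $\Lambda\int_Jg\le C\Lambda\rho d_*^{-2}\le CX_J$ by \eqref{g}. In both cases, \eqref{int} with a suitable $y\in J$ shows that $|\Phi|\le CX_J$ on $J$, and this bounds $w_{xx}$. The remaining bounds follow from the elementary inequalities on $J$
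$$
|w_x|\le o\rho^{-1}+\rho\sup_J|w_{xx}|\,,\qquad w_x^2\le Co\big(\sup_J|w_{xx}|+o\rho^{-2}\big)\,.\qedhere
$$
\end{proof}

We call a pair $(R,\kappa)$ \emph{admissible} if
$$
0<R\le R_0\,,\qquad0<\kappa\le\frac1{16}\,,\qquad\Lambda\le\kappa^2N^3\,,\qquad\kappa NR^{4/3}\le d_*\,.
$$
In this case $(\rho,\kappa)$ is admissible and Lemma~\ref{L:cell} applies for every $\rho\le R$. We set $h(t):=h(0)$ for $t<0$. The following is the main estimate of the paper. Its constant does not depend on $\kappa$.

\begin{prop}[{\bf Local Dissipation}]\label{P:diss}
If $(R,\kappa)$ is admissible, $t_1\le T$, and $x_0\in\bar I$, then
$$
\int_{t_1-R^4}^{t_1-\kappa R^4}\int_{I\cap(x_0-R,x_0+R)}h_t^2\,\rd x\,\rd t\le CN^2R^{-1/3}\,.
$$
\end{prop}

\begin{proof}
We may assume that $t_1>0$. Let $d:=\kappa NR^{4/3}$. Then $d\le d_*$ and $d^4\le N^3R^4d\le R^4$, so Lemma~\ref{L:loc} applies. With $\zeta$ and $\cC$ from \eqref{zeta}, define
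$$
\cB:=\frac12\int_I\zeta w_x^2\,,\qquad E:=N^2R^{-1/3}\,,\qquad D:=\int_I\zeta h_t^2\,,\qquad Y:=\frac{R^4D}{E}\,.
$$
Both $h_t$ and $w_t=b(h_x)h_{xt}$ vanish at $\pm1$. Two integrations by parts and \eqref{h} give
\begin{equation}\label{loc}
(\cB-\Lambda\cC)'+D=\int_Ih_t\,\mathcal{R}-\Lambda\Big(\cC'+\int_I\zeta gh_t\Big)\,,
\end{equation}
where $\mathcal{R}:=(\zeta_xb(h_x)w_x)_x+\zeta_x\Phi+\tau\zeta\sigma_x$.

Let $\delta\in(0,1]$, and divide $\bar I$ into intervals $J$ of equal length $\rho\in[\delta R/2,\delta R]$. On $J^*$, $\zeta$ is comparable to a constant $\zeta_J$, and $\sum_J\zeta_J\rho\le CR$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{sum}
\sum_J\zeta_J\rho X_J^2\le C\big(\rho^2D+N^2R\rho^{-10/3}\big)\le CR^{-2}E\big(\delta^2Y+\delta^{-10/3}\big)\,.
\end{equation}
Lemma~\ref{L:cell} shows that, on $J$,
$$
|\mathcal{R}|\le C\zeta\Big(\frac{|w_{xx}|+w_x^2}{R}+\frac{|w_x|}{R^2}\Big)\le\frac{C\zeta_JX_J}{R}\,.
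$$
Thus $\int_I\mathcal{R}^2/\zeta\le C\delta^2D+C\delta^{-10/3}R^{-4}E$. We fix $\delta$, depending only on $L$, so small that
\begin{equation}\label{e1}
\int_Ih_t\,\mathcal{R}\le\frac D4+CR^{-4}E\,.
\end{equation}

With $\delta$ fixed, \eqref{sum} implies $\sum_J\zeta_JX_J\le CNR^{-5/3}(1+Y)^{1/2}$. Lemmas~\ref{L:cell} and~\ref{L:loc} then yield
\begin{equation}\label{e2}
\begin{gathered}
\Lambda\int_I\zeta g\le CNR^{-5/3}(1+Y)^{1/2}\,,\\
\cB\le CE(1+Y)^{1/2}\,,\qquad\Lambda\cC\le C\kappa E(1+Y)^{1/2}\,.
\end{gathered}
\end{equation}
Admissibility gives $\Lambda d^{-2}\le NR^{-8/3}$. By Lemma~\ref{L:loc} and \eqref{e2}, the last term in \eqref{loc} is therefore at most
$$
\frac D4+C\Lambda^2\Big(\frac R{d^4}+\frac1{d^2}\int_I\zeta g\Big)\le\frac D4+CR^{-4}E(1+Y)^{1/2}\,.
$$
Combining this with \eqref{e1} and Young's inequality, we arrive at
\begin{equation}\label{ode}
(\cB-\Lambda\cC)'+\frac14R^{-4}EY\le CR^{-4}E\,.
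\end{equation}

Let $\theta$ be the piecewise affine function which vanishes outside $(t_1-2R^4,t_1)$ and equals $1$ on $[t_1-R^4,t_1-\kappa R^4]$. Then $-(\kappa R^4)^{-1}\le\theta'\le R^{-4}$. Since $\cB,\cC\ge0$, \eqref{e2} gives
$$
\theta'\,(\cB-\Lambda\cC)\le CR^{-4}E(1+Y)^{1/2}\,.
$$
Also $\cB(0)\le N^2\le E$ by \eqref{HN}. We multiply \eqref{ode} by $\theta^2$ and integrate over $(0,t_1)$ to obtain
$$
R^{-4}\int_0^{t_1}\theta^2Y\,\rd t\le C+CR^{-4}\int_0^{t_1}\theta(1+Y)^{1/2}\,\rd t\,.
$$
By Young's inequality the left-hand side is bounded. Hence $\int_0^{t_1}\theta^2D\,\rd t\le CE$.
\end{proof}

\begin{cor}\label{C:time}
If $s<t\le T$ and $((t-s)^{1/4},1/16)$ is admissible, then
$$
\|h(t)-h(s)\|_\infty\le CN(t-s)^{1/3}\,,\qquad\|h_x(t)-h_x(s)\|_\infty\le CN(t-s)^{1/12}\,.
$$
\end{cor}

\begin{proof}
Fix $x_0\in\bar I$. For $k\ge0$, put $r_k:=2^{-k}(t-s)^{1/4}$ and $f_k:=h(t-r_{k+1}^4)-h(t-r_k^4)$. By Proposition~\ref{P:diss}, the $L_2$-norm of $f_k$ on $I\cap(x_0-r_k,x_0+r_k)$ is at most $CNr_k^{11/6}$. Since $[f_k']\le2N$, interpolation on this interval gives $|f_k(x_0)|+r_k|f_k'(x_0)|\le CNr_k^{4/3}$. Summing over $k$ completes the proof.
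\end{proof}

We now show that the H\"older seminorm is controlled by the slope.

\begin{prop}[{\bf H\"older Estimate}]\label{P:hol}
There is $K\ge1$, depending only on $L$, such that \eqref{HP} implies
$$
\sup_{0\le t\le T}[h_x(t)]\le K\big(\Lambda^{1/3}+\|h_{xx}(0)\|_2+\ve P^{4/3}\big)\,.
$$
\end{prop}

\begin{proof}
Let $N$ be the left-hand side, which is finite by (F1). Suppose that the inequality fails for some $K>4$. Then \eqref{HN} holds. Choose $t_1\in[0,T]$ and $x_0,y_0\in\bar I$ with $r:=|x_0-y_0|>0$ and
$$
|h_x(t_1,x_0)-h_x(t_1,y_0)|\ge\tfrac12Nr^{1/3}\,.
$$
Then $Nr^{1/3}\le4\ve P\le4L$. As $N>K\ve P^{4/3}$, we get $r\le64K^{-3}P^{-1}$. Consequently $Nr^{4/3}\le4\ve$ and $Nr^{4/3}\le(4L)^4N^{-3}$, so that $Nr^{4/3}\le C_1d_*$. Moreover $\Lambda\le K^{-3}N^3$. It follows that
\begin{equation}\label{adm}
\begin{gathered}
(Br,\kappa)\ \text{ is admissible if }\ \kappa\le1/16\,,\quad C_1\kappa B^{4/3}\le1\,,\\
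\text{and $K$ is large in terms of $B$ and $\kappa$}\,.
\end{gathered}
\end{equation}
We shall choose $\delta$, $A$, $B$, $\kappa$, and finally $K$, in this order and depending only on $L$.

By \eqref{adm} and Corollary~\ref{C:time}, we can fix $\delta\in(0,1)$ such that
\begin{equation}\label{osc}
|h_x(t,x_0)-h_x(t,y_0)|\ge\tfrac14Nr^{1/3}\qquad\text{for }t\in\mathcal{T}:=[t_1-2\delta^4r^4,\,t_1-\delta^4r^4]\,.
\end{equation}
For $t\le0$ the left-hand side is at most $r^{1/2}N/K$, so $\mathcal{T}\subset(0,T]$. Let $A\ge1$, and let $J$ be an interval of length $Ar$ containing $x_0$ and $y_0$. Since $|h_{xx}|\le C|w_x|$, Lemma~\ref{L:cell} and \eqref{osc} give
$$
\tfrac14Nr^{1/3}\le CAr^2\|h_t\|_{L_1(J^*)}+CA^{-2/3}Nr^{1/3}\,,\qquad t\in\mathcal{T}\,.
$$
We fix $A$ so that the last term is at most $Nr^{1/3}/8$. Then $\|h_t\|_{L_1(J^*)}\ge cNr^{-5/3}$ on $\mathcal{T}$, whence
$$
\int_{\mathcal{T}}\int_{J^*}h_t^2\ge c_1N^2r^{-1/3}\,.
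$$

Now let $B\ge2A$, and let $\kappa\le\delta^4B^{-4}$ be as in \eqref{adm}. The admissibility of $(Br,\kappa)$ justifies the above use of Lemma~\ref{L:cell}. The cylinder of Proposition~\ref{P:diss} with $R=Br$ contains $\mathcal{T}\times J^*$, up to a null set. Hence $c_1\le CB^{-1/3}$, where $c_1$ and $C$ depend only on $L$. This is false for $B$ large.
\end{proof}

Let $M\ge\|u^0_{xx}\|_2$, so that $\|u^0_x\|_\infty\le M$. Fix $P_0=P_0(\tau,\lambda,M)$ with
$$
P_0\ge1+\sqrt\tau+M\,,\qquad P_0^{4/3}\ge7\lambda^{1/3}+M\,.
$$

\begin{cor}\label{C:sum}
Assume \eqref{HP} with $P\ge P_0$. Then \eqref{HN} holds with $N:=2K\ve P^{4/3}$. For this $N$ we have $d_*\ge c\ve$, and $(R_1,1/16)$ is admissible for $R_1:=c/P$. For $s,t\in[0,T]$,
\begin{equation}\label{hold}
\begin{gathered}
{}[u_x(t)]\le CP^{4/3}\,,\qquad\|u_x(t)-u_x(s)\|_\infty\le CP^{4/3}|t-s|^{1/12}\,,\\
\|u(t)-u(s)\|_\infty\le CP^{7/3}|t-s|^{1/3}\,.
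\end{gathered}
\end{equation}
\end{cor}

\begin{proof}
Proposition~\ref{P:hol} gives \eqref{HN}. Since $\ve P\le L$, we have $N^{-3}\ge(2K)^{-3}L^{-4}\ve$, and thus $d_*\ge c\ve$. Also $\Lambda\le N^3/256$, and admissibility follows. The estimates in time come from Corollary~\ref{C:time} if $|t-s|\le R_1^4$, and from $|u|,|u_x|\le P$ otherwise.
\end{proof}

\section{Touchdown: Proofs of Theorems~\ref{T1} and~\ref{T2}}\label{s6}

A second use of Proposition~\ref{P:diss} shows that a solution cannot survive for long once its gap is small.

\begin{prop}[{\bf Lower Bound on the Gap}]\label{P:gap}
Assume \eqref{HP} with $P\ge P_0$. There is $c>0$, depending only on $L$, $P$, and $\lambda$, such that
$$
1+u(t,x)\ge c\min\{1,(T-t)^{1/3}\}\,,\qquad(t,x)\in[0,T]\times\bar I\,.
$$
\end{prop}

\begin{proof}
Take $N$ and $R_1$ from Corollary~\ref{C:sum}. The number $\mu:=\Lambda N^{-3}$ depends only on $L$, $P$, and $\lambda$. Fix $(t_0,x_0)$ and define $r$ by $h(t_0,x_0)=Nr^{4/3}$. It suffices to find $B=B(L,\mu)$ such that
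\begin{equation}\label{contra}
Br\le R_1\qquad\text{and}\qquad t_0+(Br)^4\le T
\end{equation}
cannot both hold. Assume \eqref{contra} with $B\ge4$.

By Corollary~\ref{C:time} and \eqref{growth}, $h\le CNr^{4/3}$ for $t\in[t_0,t_0+r^4]$ and $|x-x_0|\le r$. As $(Br,1/16)$ is admissible, $Nr^{4/3}\le16B^{-4/3}d_*$. For $B$ large, \eqref{g} thus gives $g\ge cN^{-2}r^{-8/3}$ on this set. Let $2\le A\le B/2$, and let $J$ be an interval of length $Ar$ containing $\bar I\cap[x_0-r,x_0+r]$. Lemma~\ref{L:cell} yields
$$
c\mu Nr^{-5/3}\le\Lambda\int_Jg\le C\|h_t\|_{L_1(J^*)}+CA^{-5/3}Nr^{-5/3}\,,\qquad t\in[t_0,t_0+r^4]\,.
$$
We fix $A=A(L,\mu)$ so large that the last term is absorbed. Then
$$
\int_{t_0}^{t_0+r^4}\int_{J^*}h_t^2\ge c_2N^2r^{-1/3}\,,\qquad c_2=c_2(L,\mu)>0\,.
$$
Proposition~\ref{P:diss} with $R=Br$, $\kappa=1/16$, and $t_1=t_0+R^4$ gives $c_2\le CB^{-1/3}$. This fails for $B$ large.
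\end{proof}

\begin{lem}\label{L:cont}
If \eqref{slope} holds and $\inf(1+u)>0$ on $[0,T_m)\times I$, then $T_m=\infty$. Moreover, the orbit is relatively compact in $C^3(\bar I)$, and its cluster points as $t\to\infty$ are steady states.
\end{lem}

\begin{proof}
Here constants may depend on the solution, but not on time. By Corollary~\ref{C:sum} and \eqref{g}, $g$ is bounded. By \eqref{energy} and \eqref{dir},
$$
\sup_{t<T_m}\|u(t)\|_{H^2}+\int_0^{T_m}\|u_t\|_2^2\,\rd t<\infty\,.
$$
We write \eqref{h} as $u_t+b(h_x)^2u_{xxxx}=f$, where $|f|\le C(1+|u_{xx}u_{xxx}|+|u_{xx}|^3)$. Interpolation with the $H^2$-bound gives
$$
\|u_{xx}\|_\infty\le C\|u\|_{H^{15/4}}^{2/7}\,,\qquad\|u_{xxx}\|_2\le C\|u\|_{H^{15/4}}^{4/7}\,.
$$
Hence $\|f\|_2\le C(1+\|u\|_{H^{15/4}}^{6/7})$, and consequently $\|u\|_{H^4}\le C(1+\|u_t\|_2)$.

The operators $b(h_x(t))^2\partial_x^4$ with domain $H^4_D(I)$ are positive and self-adjoint for the weights $b(h_x(t))^{-2}$, which are bounded above and below. They are therefore uniformly sectorial in $L_2(I)$. By \eqref{hold}, they are uniformly H\"older continuous in $t$ with values in $\mathcal{L}(H^4_D(I),L_2(I))$. The estimates for evolution operators in \cite[Section~II.5.1]{Amann95} give, for $t_0\le t\le t_0+2$ and $t<T_m$,
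$$
\|u(t)\|_{H^{15/4}}\le C\|u(t_0)\|_{H^4}+C\int_{t_0}^t(t-s)^{-15/16}\big(1+\|u(s)\|_{H^{15/4}}^{6/7}\big)\,\rd s\,.
$$
Taking the supremum in $t$ and using Young's inequality, we find
$$
\|u(t)\|_{H^{15/4}}\le C(1+\|u(t_0)\|_{H^4})\,.
$$
Every unit interval in $[0,T_m)$ contains a time $t_0$ with $\|u_t(t_0)\|_2\le C$. Thus $u$ is bounded in $H^{15/4}(I)$, which embeds compactly in $C^3(\bar I)$, and $T_m=\infty$ by (F2).

Given $t_n\to\infty$, choose $s_n\in[t_n,t_n+1]$ with $\|u_t(s_n)\|_2\to0$. Then $u(s_n)$ is bounded in $H^4(I)$, and $u(s_n)-u(t_n)\to0$ in $L_2(I)$. By (F3) we can pass to the limit in \eqref{u} at the times $s_n$. So every cluster point of $(u(t_n))$ is a steady state.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Choose $P\ge P_0$ bounding the supremum in \eqref{slope}, and $L\ge\max\{1,\ve P\}$. Then \eqref{HP} holds for every $T<T_m$, and (i) is \eqref{hold}. Letting $T\to T_m$ in Proposition~\ref{P:gap} gives the lower bounds in (ii) and (iii). The rest of (ii) is Lemma~\ref{L:cont}.

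Let $T_m<\infty$. The limit $u(T_m)$ exists by (i). The set $\Sigma$ is nonempty by Lemma~\ref{L:cont}, and it does not contain $\pm1$. Inequality \eqref{growth} at time $T_m$ gives $1+u(T_m,x)\le C\,\mathrm{dist}(x,\Sigma)^{4/3}$. Together with (i), this proves \eqref{rate}.

For (iv), the functions $V_r$ satisfy the estimates in (i), and $V_r(0,0)=\partial_xV_r(0,0)=0$. Along a subsequence, $V_r$ and $\partial_xV_r$ thus converge locally uniformly. The bounds on $V$ follow from \eqref{rate}. Set $W_r:=\ve^{-1}r^{-1/3}w$, where $w$, $h$, $\sigma$, and $g$ are evaluated at $(T_m+r^4t,x_0+rx)$. Equation \eqref{h} becomes
$$
\partial_tV_r+\partial_x\big(b(h_x)\partial_x^2W_r\big)=\tau r^2\partial_x\big(\ve^{-1}r^{-1/3}\sigma\big)-\lambda\,h^2g\,V_r^{-2}\,.
$$
Since $h_x=\ve r^{1/3}\partial_xV_r$, we have $b(h_x)\to1$ and $W_r\to\partial_xV$ locally uniformly, and the tension term tends to zero in distributions. By Lemma~\ref{L:cell} and Proposition~\ref{P:diss} at scales comparable to $r$, $\partial_x^2W_r$ is bounded in $L_{2,\rm loc}((-\infty,0)\times\R)$. It therefore converges weakly to $\partial_x^3V$. Finally, $h^2g\to1$ locally uniformly by Lemma~\ref{L:pot}(iii). So $V$ solves the stated equation in distributions, and it is smooth for $t<0$ by interior regularity.
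\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $P\ge P_0+1$ and $L:=\max\{1,\ve P\}$. By \eqref{hold} and a continuity argument, there is $t_*\in(0,1]$, depending only on $L$ and $P$, with the following property:
\begin{equation}\label{prop}
\|u_x\|_\infty\le P-1\ \text{ on }[0,t']\quad\Longrightarrow\quad\|u_x\|_\infty\le P\ \text{ on }[0,t'+t_*]\cap[0,T_m)\,.
\end{equation}
In this situation, Proposition~\ref{P:gap} gives
\begin{equation}\label{short}
\min\{t_*,T_m-t'\}\le C\big(\min_{\bar I}(1+u(t'))\big)^3\,.
\end{equation}

For (i), take $P=P_0+1$ and $t'=0$. If $Cm_0^3<t_*$, then \eqref{short} forces $T_m<t_*$, and \eqref{slope} follows from \eqref{prop}. The bounds on $T_m$ follow from \eqref{rate} at $t=0$.

For (ii), let $u$ be touching. Take $M:=\|u^0_{xx}\|_2+1$ and $P\ge P_0+1$ such that $|u_x|\le P-2$. Let $\delta>0$ be small and $t':=T_m-\delta$. If $\tilde u^0$ is close to $u^0$, the corresponding solution $\tilde u$ exists on $[0,t']$ and differs from $u$ by at most $\delta^{1/3}$ in $C^1(\bar I)$. Then $\min(1+\tilde u(t'))\le C\delta^{1/3}$ by \eqref{rate}. For $\delta$ small, \eqref{short} applied to $\tilde u$ gives $0<\tilde T_m-t'\le C\delta<t_*$. By \eqref{prop}, $\tilde u$ is touching, and $|\tilde T_m-T_m|\le C\delta$.
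\end{proof}

\section{Thin Devices: Proofs of Theorem~\ref{T3} and Corollary~\ref{C4}}\label{s7}

Corollary~\ref{C:sum} bounds the H\"older seminorm in terms of the slope. We close the loop by using the global energy to bound the slope by a smaller power of itself.

\begin{proof}[Proof of Theorem~\ref{T3}]
We take $L=1$ and $P_0=P_0(\tau,\bar\lambda,M)$. Constants depend only on $\tau$, $\bar\lambda$, and $M$. Let $T<T_m$ and $P:=\max_{[0,T]}\|u_x\|_\infty$. We claim that
\begin{equation}\label{boot}
P_0\le P\le1/\ve\quad\Longrightarrow\quad P\le CP^{8/9}\,.
\end{equation}

Assume that $P_0\le P\le1/\ve$, so that Corollary~\ref{C:sum} applies. Since $|w|\le\ve P$, the two intervals of length $R_0$ adjacent to $\pm1$ contain points $y_\pm$ with $|\Phi(y_\pm)|\le C\ve P^3$. Hence \eqref{int} gives
$$
\Lambda\int_{y_-}^{y_+}g\le C\ve\big(\|u_t\|_2+P^3\big)\,.
$$
The set $\{h\le d_*\}$ lies in $(y_-,y_+)$, and on it $2\Lambda g\ge\ve\lambda(1+u)^{-2}$ by \eqref{g}. Outside this set, $1+u\ge c$. Therefore $\lambda\int_I(1+u)^{-2}\le C(\|u_t\|_2+P^3)$. Put $Z(t):=\int_0^t\|u_t\|_2^2$. We divide \eqref{energy} by $\ve^2$ and use \eqref{dir} and the Cauchy-Schwarz inequality to get
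\begin{equation}\label{Z}
\|u_{xx}(t)\|_2^2+Z(t)\le C\Big(1+\lambda\int_I\frac{\rd x}{1+u(t)}\Big)\le C\big(P^{3/2}+\|u_t(t)\|_2^{1/2}\big)\,.
\end{equation}

Let $s:=P^{-16/3}$, so that $s^{-1/3}=P^{16/9}\ge P^{3/2}$. Suppose that $\|u_t\|_2^{1/2}\ge K_1s^{-1/3}$ throughout an interval $[t-s,t]\subset[0,T]$, with $K_1\ge1$. Then \eqref{Z} gives $Z'\ge cZ^4$ there, while $Z(t-s/2)\ge K_1^4s^{-1/3}/2$. Integrating $(Z^{-3})'\le-3c$ over $[t-s/2,t]$ yields $3cs/2\le8K_1^{-12}s$. This is false for a suitable constant $K_1$.

By \eqref{Z}, every such interval thus contains a time $t'$ with
$$
\|u_x(t')\|_\infty\le\|u_{xx}(t')\|_2\le Cs^{-1/6}=CP^{8/9}\,.
$$
For $t<s$ the same bound holds with $t'=0$. Now \eqref{hold} gives, for all $t\in[0,T]$,
$$
\|u_x(t)\|_\infty\le CP^{8/9}+CP^{4/3}s^{1/12}\le CP^{8/9}\,.
$$
This proves \eqref{boot}.

With $C$ from \eqref{boot}, set $P_*:=\max\{P_0,C^9\}$ and $\ve_0:=1/(P_*+1)$. For $\ve\le\ve_0$, $P$ cannot lie in $(P_*,P_*+1]$. Since $P$ is continuous in $T$ and starts below $P_0$, it never exceeds $P_*$. The remaining statements follow from Theorem~\ref{T1}.
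\end{proof}

\begin{proof}[Proof of Corollary~\ref{C4}]
For fixed $\lambda$ and $M$, the estimates of Theorem~\ref{T1} hold uniformly for $\ve\le\ve_0$, by Theorem~\ref{T3}. Here $N\le C\ve$ and $d_*\ge c\ve$. On any time interval on which $1+u_\ve\ge c$, we have two further facts. By the first inequality in \eqref{Z}, $u_\ve$ is bounded in $L_\infty(H^2)$ and $\partial_tu_\ve$ in $L_2(L_2)$. By Lemma~\ref{L:pot}, $\ve^2g$ is bounded and $\ve^2g-(1+u_\ve)^{-2}\to0$ pointwise in $I$. These facts and convergence in $C^1(\bar I)$ allow us to pass to the limit in the weak form of \eqref{u}, because the quadratic bending term carries a factor $\ve^2$.

(i) Along a subsequence, $T_m^\ve\to T_0\in[0,\infty]$, and $u_\ve\to v$ in $C([0,T],C^1(\bar I))$ for all $T$. The upper bound in \eqref{rate} at $t=0$ shows that $T_0>0$. The limit inherits the H\"older estimates and the bound $1+v\ge c\min\{1,(T_0-t)^{1/3}\}$ on $[0,T_0)$. It is a weak solution to \eqref{sg}, \eqref{bc} there. By Gronwall's lemma, weak solutions are unique as long as they stay above $-1$. If $T_0<\infty$, then $\min v(T_0)=-1$. Hence $T_0=T_m^0$ and $v=u_0$, so the whole family converges. The upper bound in \eqref{rate} follows from the H\"older estimates as before.

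(ii) Otherwise there are $\ve_n\to0$ and global solutions whose initial data obey the given bound. Theorem~\ref{T1}(ii) provides steady states $U_n$ which are uniformly bounded in $C^{1,1/3}(\bar I)\cap H^2(I)$ and satisfy $1+U_n\ge c$. A subsequence converges to a steady state of \eqref{sg} in $\cU$. This contradicts $\lambda>\lambda_*$.

(iii) We first construct a strictly stable steady state of \eqref{sg} by the usual monotone iteration, cf.\ \cite{LW14}. Let $U\in\cU$ be a steady state for some voltage $\lambda'>\lambda$. The inverse $\cG$ of $\partial_x^4-\tau\partial_x^2$ with clamped ends preserves positivity, and $\cG1>0$ in $I$ \cite{LWsign}. The iterates of $v\mapsto-\lambda\cG\big((1+v)^{-2}\big)$, starting from $0$, thus decrease to a steady state $U_\lambda\ge U$. Put $q:=2(1+U_\lambda)^{-3}$ and $\phi:=U_\lambda-U\ge0$. By convexity,
$$
\phi\ge\lambda\cG(q\phi)+(\lambda'-\lambda)\cG1\,.
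$$
The compact self-adjoint operator $\lambda q^{1/2}\cG q^{1/2}$ preserves positivity, so its largest eigenvalue $\nu$ has an eigenfunction $e\ge0$. Testing the last inequality with $q^{1/2}e$ gives $\nu<1$. Hence the second variation of
$$
\cE_0(v):=\int_I\Big(\frac{v_{xx}^2}2+\frac{\tau v_x^2}2-\frac\lambda{1+v}\Big)
$$
at $U_\lambda$ is coercive on $H^2_D(I)$.

There are therefore $\delta>0$ and a closed ball in $H^2_D(I)$ centered at $U_\lambda$ such that $1+v\ge\delta$ in the ball and $\cE_0\ge\cE_0(U_\lambda)+\delta$ on its boundary. By \eqref{dir}, $\ve^{-2}\cE\to\cE_0$ uniformly on this ball. For small $\ve$, \eqref{energy} shows that the solution starting from $U_\lambda$ never leaves the ball. By Lemma~\ref{L:cont}, it is global and its cluster points are steady states.
\end{proof}

\end{document}
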